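\documentclass[12pt,oneside]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[capitalize]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\co{\colon\thinspace}

\begin{document}

\title{Virtual domination of 3-manifolds in linear degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed oriented $3$--manifold with positive simplicial volume. We show that every closed oriented $3$--manifold triangulated with $n$ tetrahedra receives a degree one map from a cover of $M$ with $O(n)$ sheets. The least possible number of sheets is comparable to the integral simplicial volume of the target. We also show that the least degree of a cover whose first homology has a given finite abelian group $A$ as a summand is comparable to $\log|A|$. These are sharp quantitative forms of theorems of Sun, of Liu--Sun and of Chu--Groves.
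\end{abstract}

\maketitle

\section{Introduction}

Sun proved in \cite{Sun-I} that if $M$ is a closed hyperbolic $3$--manifold and $N$ is any closed $3$--manifold, then some finite cover of $M$ maps to $N$ with degree two. (Manifolds in this paper are compact and oriented, and they are connected unless we say otherwise.) Liu and Sun \cite{LiuSun} lowered the degree of the map to one, and Sun \cite{Sun-II} extended their result to all closed $M$ with positive simplicial volume.

In these papers the cover is found by separating a subgroup of $\pi_1(M)$ which is built from $N$, and its number of sheets is not estimated. This leaves open the problem of how large the cover has to be in terms of $N$. We solve this problem for every $N$, up to a factor depending only on $M$.

The answer is best stated for homology classes. Let $Z$ be a path-connected space and let $\alpha\in H_3(Z;\Z)$. The \emph{integral norm} $\|\alpha\|_\Z$ is the least value of $\sum|m_i|$ over all integral singular cycles $\sum m_is_i$ which represent $\alpha$. For the fundamental class of a closed manifold this is the integral simplicial volume. Let $d_M(\alpha)$ be the least degree of a connected cover $M'\to M$ for which there is a map $f\co M'\to Z$ with $f_*[M']=\alpha$.

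\begin{theorem}\label{t:main}
Let $M$ be a closed $3$--manifold with positive simplicial volume. There is a constant $C=C(M)$ such that
\[
C^{-1}\,\|\alpha\|_\Z\ \le\ d_M(\alpha)\ \le\ C\,\|\alpha\|_\Z
\]
for every path-connected space $Z$ and every nonzero $\alpha\in H_3(Z;\Z)$.
\end{theorem}

\begin{corollary}\label{c:tetrahedra}
For $M$ as above there is a constant $C'$ such that every closed $3$--manifold triangulated with $n$ tetrahedra receives a degree one map from a cover of $M$ with at most $C'n$ sheets.
\end{corollary}

The linear bound cannot be improved, as one sees by comparing simplicial volumes when the targets are the covers of a fixed hyperbolic manifold. The same comparison shows that the hypothesis on $M$ is necessary.

The closest earlier result is a stable one, due to Gaifullin \cite{Gaifullin}; see also \cite{DLSW}. He considers covers of degree $d$ which represent some multiple $k\alpha$, and shows that the infimum of the ratios $d/|k|$ is comparable to the real $\ell^1$--seminorm of $\alpha$. This bounds neither $d$ nor $k$. In dimension three it follows from \cref{t:main} on replacing $\alpha$ by $k\alpha$ and letting $k\to\infty$.

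By \cref{c:tetrahedra}, any invariant which cannot increase along a degree one map grows as fast among the covers of $M$ as it does among all triangulated $3$--manifolds, up to a linear change of variable. Here is one example. Bergeron, \c{S}eng\"un and Venkatesh \cite{BSV} conjecture that in congruence covers of a closed arithmetic hyperbolic $3$--manifold, the second homology is spanned by surfaces whose genus is polynomial in the degree. Without the congruence hypothesis this fails for every base manifold.

\begin{corollary}\label{c:genus}
For $M$ as above there are $c>0$ and covers $M_j\to M$, of degrees $d_j\to\infty$, such that every family of closed surfaces which spans $H_2(M_j;\Q)$ contains a surface of genus at least $e^{cd_j}$.
\end{corollary}

Our second theorem concerns torsion, and it allows $M$ to have boundary. The existence of the covers below, with no bound on their degree, is due to Sun \cite{Sun-VHT} in the closed hyperbolic case and to Chu and Groves \cite{CG} in general.

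\begin{theorem}\label{t:torsion}
Let $M$ be an irreducible $3$--manifold whose boundary is a (possibly empty) union of tori, and assume that $M$ is not a graph manifold. For a nontrivial finite abelian group $A$, let $d_M(A)$ be the least degree of a connected cover $M'\to M$ such that $A$ is a direct summand of $H_1(M';\Z)$. There is a constant $C=C(M)$ such that
\[
C^{-1}\log|A|\ \le\ d_M(A)\ \le\ C\log|A|
\]
for all such $A$.
\end{theorem}

The idea of both proofs is to use an existence theorem only once, for a single model space, and then to encode the target in a small cover of the model. In \cref{s:colored} we represent a homology class by a branched cover of $S^3$, and use a spin structure to make all of the branching orders odd. In \cref{s:B} we remove the branching, which turns it into an unbranched cover of one fixed manifold $B$. We prove \cref{t:main} and its corollaries in \cref{s:proof}. \cref{t:torsion} is proved in \cref{s:torsion}, where the model is a $2$--complex from \cite{Sun-VHT,CG}.

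Several ingredients come from earlier work. Gaifullin also converts a colored complex into a cover of a fixed manifold, by a different construction. Replacing $2$--handles by thickened surfaces, and then pinching them back, is the device of \cite{Sun-I}. A $\Z/2$ obstruction related to framings is also what has to be overcome in \cite{LiuSun}. We do not estimate how our constants depend on $M$.

\section{Colored complexes}\label{s:colored}

This section is combinatorial. The complexes below are those of crystallization theory \cite{FGG}, and their maps to $S^3$ go back to Alexander \cite{Alexander}.

Let $\Delta$ be the standard oriented $3$--simplex, with vertices colored $0,1,2,3$. By \emph{face $i$} we mean the face opposite the vertex of color $i$.

\begin{definition}
Let $E$ be a nonempty finite set, and let $\sigma_0,\dots,\sigma_3$ be permutations of $E$. Take two copies $\Delta_e^+$ and $\Delta_e^-$ of $\Delta$ for each $e\in E$. For all $i$ and $e$, glue face $i$ of $\Delta_e^+$ to face $i$ of $\Delta_{\sigma_i(e)}^-$ by the identity. The resulting space $Y$ is a \emph{colored complex with $|E|$ sheets}.
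\end{definition}

We allow $Y$ to be disconnected, and it need not be a manifold at its vertices. Give each $\Delta_e^+$ the orientation of $\Delta$, and each $\Delta_e^-$ the opposite one. The sum of the oriented tetrahedra is a cycle, whose class we denote by $[Y]$. If $Y$ has $d$ sheets then it has $2d$ tetrahedra and $4d$ triangles.

The colored complex with one sheet is $S^3$. The identity maps of the tetrahedra define a map $\pi\co Y\to S^3$, which is a $d$--fold covering over the complement of the $1$--skeleton. Write $\{i,j,k,l\}=\{0,1,2,3\}$. The edges of $Y$ whose endpoints have colors $i$ and $j$ correspond to the cycles of the permutation $\sigma_l^{-1}\sigma_k$. The \emph{order} $a(\varepsilon)$ of an edge $\varepsilon$ is the length of its cycle. There are $2a(\varepsilon)$ tetrahedra around $\varepsilon$, and along the interior of $\varepsilon$ the map $\pi$ has the form
\begin{equation}\label{e:model}
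D^2\times(0,1)\to D^2\times(0,1),\qquad (z,t)\mapsto\bigl(z^{a(\varepsilon)},t\bigr).
\end{equation}
In particular, the complement of the vertices of $Y$ is an open oriented $3$--manifold.

\begin{lemma}\label{l:represent}
Let $\alpha\in H_3(Z;\Z)$ be nonzero. There are a colored complex $Y$ with $12\|\alpha\|_\Z$ sheets and a map $f\co Y\to Z$ such that $f_*[Y]=\alpha$.
\end{lemma}

\begin{proof}
Let $n=\|\alpha\|_\Z$, and represent $\alpha$ by a sum of $n$ singular simplices with coefficients $\pm1$. Orient the domain of each according to its coefficient. Since the sum is a cycle, its $4n$ signed faces cancel in pairs. Glue the domains together along these pairs by the order-preserving affine maps. This gives a space $Y$ with a map $f\co Y\to Z$. Each gluing reverses the boundary orientations, so the sum of the oriented tetrahedra is a cycle, and $f$ carries its class to $\alpha$.

Now subdivide each tetrahedron barycentrically, and give the barycenter of a $k$--dimensional face the color $k$. The gluings preserve colors. The colors identify each of the $24n$ small tetrahedra with $\Delta$. Call a small tetrahedron positive if this identification preserves orientation, and negative otherwise. Two small tetrahedra which are glued along a face induce opposite orientations on it, so they have opposite signs. Thus, for each $i$, gluing along face $i$ is a bijection from the positive tetrahedra to the negative ones. This exhibits $Y$ as a colored complex with $12n$ sheets.
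\end{proof}

\subsection{Odd orders}

We say that a colored complex is \emph{odd} if all of its edges have odd order.

\begin{lemma}\label{l:odd}
Let $Y$ be a colored complex with $d$ sheets. There are an odd colored complex $Y'$ with at most $5d$ sheets and a map $Y'\to Y$ which carries $[Y']$ to $[Y]$.
\end{lemma}

\begin{proof}
We use the following modification, which is one of the dipole moves of \cite{FGG}. Let $\tau$ be a triangle of $Y$, say face $i$ of $\Delta_e^+$. Add a new element $*$ to $E$, and define new permutations by
\[
\sigma_i'(e)=*,\qquad \sigma_i'(*)=\sigma_i(e),\qquad \sigma_j'(*)=*\quad(j\ne i),
\]
leaving all other values unchanged. Geometrically, we cut $Y$ open along $\tau$ and insert a ball made of two tetrahedra glued along three faces. There are three new edges, each of order $1$. The order of each of the three edges of $\tau$ increases by one, and no other order changes. (The edges of $\tau$ are distinct, because they have different pairs of colors.) Flattening the ball onto $\tau$ defines a map back to $Y$ which preserves fundamental classes.

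This modification can be made at any set $\mathcal T$ of triangles simultaneously, and doing so adds at most $4d$ sheets. It therefore suffices to find $\mathcal T$ such that
\begin{equation}\label{e:parity}
\#\{\tau\in\mathcal T:\varepsilon\subset\tau\}\equiv a(\varepsilon)-1\pmod 2
\end{equation}
for every edge $\varepsilon$ of $Y$.

Let $V$ be the complement of the vertices of $Y$, smoothed so that $\pi$ is a local diffeomorphism away from the edges and is given by \eqref{e:model} near them. Let $U\subset V$ be the complement of the $1$--skeleton. There are two spin structures on $U$ to compare. The first is the restriction of a spin structure on $V$, which exists because orientable $3$--manifolds are spin. The second is pulled back from $S^3$ by $\pi$. Their difference is a class $s\in H^1(U;\Z/2)$.

Let $\mu_\varepsilon\subset U$ be a small meridian of the edge $\varepsilon$. The radial, angular and vertical directions in \eqref{e:model} define a loop of frames along $\mu_\varepsilon$. Relative to a frame which extends over the meridian disc, this loop makes one full turn. Hence it does not lift to a closed loop in the first spin structure. Its image under $\pi$ runs $a(\varepsilon)$ times around the corresponding loop of frames in $S^3$. Hence it lifts to a closed loop in the second spin structure exactly when $a(\varepsilon)$ is even. We conclude that
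\[
s(\mu_\varepsilon)\equiv a(\varepsilon)-1\pmod 2 .
\]

The space $U$ deformation retracts to the dual graph of $Y$, which has one edge for each triangle. So $s$ is represented by the indicator function of a set $\mathcal T$ of triangles. The loop $\mu_\varepsilon$ crosses each triangle containing $\varepsilon$ exactly once, and crosses no others. This gives \eqref{e:parity}.
\end{proof}

\section{The manifold $B$}\label{s:B}

We now construct a closed $3$--manifold whose covers of linear degree represent all homology classes.

Remove a small open corner at each vertex of $\Delta$. For a colored complex $Y$, let $Y^\circ\subset Y$ be the union of the truncated tetrahedra. This is a compact, possibly disconnected, $3$--manifold, and $Y$ is obtained from it by coning off each boundary component. In particular $S^\circ:=(S^3)^\circ$ is the complement of four open balls. The edges of $S^3$ meet $S^\circ$ in six disjoint properly embedded arcs. Fix disjoint tubular neighborhoods $D^2\times I$ of these arcs.

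Let $F$ be a torus with an open disc removed, and identify $\partial F$ with $\partial D^2$.

\begin{definition}
The manifold $K$ is obtained from $S^\circ$ by replacing each of the six tubes $D^2\times I$ with a copy of $F\times I$. The manifold $B$ is $DK\,\#\,(S^1\times S^2)$, where $DK$ is the double of $K$ along its boundary.
\end{definition}

The next lemma is the reason for working with odd complexes. It is false for even $a$, since a commutator is an even permutation.

\begin{lemma}\label{l:F}
For every odd $a\ge1$ there is a cover $F_a\to F$ of degree $a$ such that $\partial F_a$ is connected.
\end{lemma}

\begin{proof}
The group $\pi_1(F)$ is free on two generators whose commutator is the boundary. Let them act on $\Z/a$ by $u\mapsto u+1$ and $u\mapsto-u$. The commutator acts as a translation by $\pm2$, which is an $a$--cycle.
\end{proof}

\begin{lemma}\label{l:unbranch}
Let $Y$ be an odd colored complex with $d$ sheets. There are a possibly disconnected cover $K_Y\to K$ of degree $d$ and a map
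\[
q\co(K_Y,\partial K_Y)\to(Y^\circ,\partial Y^\circ)
\]
which preserves relative fundamental classes.
\end{lemma}

\begin{proof}
Over the complement of the six tubes, $\pi\co Y^\circ\to S^\circ$ is a covering of degree $d$. The preimage of the tubes consists of one cylinder $D^2\times I$ for each edge $\varepsilon$ of $Y$, and on this cylinder $\pi$ is the map $(z,t)\mapsto(z^a,t)$, where $a=a(\varepsilon)$.

The maps $\partial F_a\to\partial F=\partial D^2$ and $z\mapsto z^a$ are both connected $a$--fold covers of the circle. We may therefore identify $\partial F_a$ with $\partial D^2$ so that they agree. Define $K_Y$ by replacing the cylinder of each edge $\varepsilon$ with $F_{a(\varepsilon)}\times I$. The coverings $F_a\times I\to F\times I$ agree with $\pi$ along $\partial F_a\times I$, so together they define a covering $K_Y\to K$ of degree $d$.

For each $a$, extend the identification $\partial F_a=\partial D^2$ to a map $F_a\to D^2$. Define $q$ to be the product of this map with the identity of $I$ on each $F_a\times I$, and to be the identity elsewhere. Then $q$ maps boundary to boundary. It is an orientation-preserving homeomorphism over the complement of the cylinders, and this complement meets every component of $Y^\circ$. So $q$ has degree one over each component.
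\end{proof}

\begin{theorem}\label{t:B}
Let $Z$ be path-connected and let $\alpha\in H_3(Z;\Z)$ be nonzero. There are a connected cover $B'\to B$ of degree at most $60\|\alpha\|_\Z$ and a map $g\co B'\to Z$ such that $g_*[B']=\alpha$.
\end{theorem}

\begin{proof}
By \cref{l:represent,l:odd} there are an odd colored complex $Y$ with $d\le60\|\alpha\|_\Z$ sheets and a map $f\co Y\to Z$ with $f_*[Y]=\alpha$. Choose $z_0\in Z$. The cones on the components of $\partial Y^\circ$ are disjoint and contractible, and $Z$ is path-connected. So after a homotopy we may assume that $f$ maps all of these cones to $z_0$. By excision and \cref{l:unbranch}, the map
\[
f\circ q\co(K_Y,\partial K_Y)\to(Z,z_0)
\]
carries the relative fundamental class to $\alpha\in H_3(Z,z_0;\Z)\cong H_3(Z;\Z)$.

The double $DK_Y$ is a $d$--fold cover of $DK$, but it may be disconnected. The summand $S^1\times S^2$ is there to correct this. Choose a ball $Q$ in the interior of the mirror copy of $K$ in $DK$. We regard $B$ as the result of removing two small balls from the interior of $Q$ and gluing the first of the resulting spheres to the second. Index the components of the preimage of $Q$ in $DK_Y$ by $\Z/d$. Remove the preimages of the two small balls, and for each $j\in\Z/d$ glue the first sphere in component $j$ to the second sphere in component $j+1$. The result is a $d$--fold cover $B'\to B$. It is connected, because every component of $DK_Y$ contains a preimage of $Q$.

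The manifold $B'$ contains $K_Y$. Let $g$ be $f\circ q$ on $K_Y$, and let it be constant with value $z_0$ elsewhere. By excision, $g_*[B']=\alpha$.
\end{proof}

\section{Virtual domination and the proof of \cref{t:main}}\label{s:proof}

We pass from $B$ to $M$ by means of the following result. It is due to Liu and Sun \cite{LiuSun} when $M$ is hyperbolic, and to Sun \cite{Sun-II} in general.

\begin{theorem}\label{t:Sun}
Let $M$ and $N$ be closed $3$--manifolds, and suppose that $M$ has positive simplicial volume. Then some finite cover of $M$ admits a degree one map to $N$.
\end{theorem}

\begin{proof}[Proof of \cref{t:main}]
Apply \cref{t:Sun} with $N=B$. This gives a cover $M_1\to M$ of some degree $k$ and a degree one map $h\co M_1\to B$. Both are chosen independently of $Z$ and $\alpha$.

Given $\alpha$, let $B'\to B$ and $g\co B'\to Z$ be as in \cref{t:B}, and let $d$ be the degree of this cover. Let $M'\to M_1$ be its pullback by $h$, and let $h'\co M'\to B'$ be the map covering $h$. A degree one map is surjective on fundamental groups, so $M'$ is connected. Computing the degree of $M'\to B$ in two ways gives $d\cdot\deg(h')=d$, so $h'$ has degree one. Thus $(g\circ h')_*[M']=\alpha$, and
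\[
d_M(\alpha)\le kd\le60k\,\|\alpha\|_\Z .
\]

For the lower bound, fix a simplicial triangulation of $M$ with $t$ tetrahedra. A cover of degree $d$ has an integral fundamental cycle with $td$ simplices. Pushing this cycle forward shows that $\|\alpha\|_\Z\le t\,d_M(\alpha)$.
\end{proof}

\begin{proof}[Proof of \cref{c:tetrahedra}]
Suppose that $N$ is triangulated with $n$ tetrahedra, where arbitrary face pairings are allowed. The barycentric subdivision gives a fundamental cycle with $24n$ simplices. Now apply \cref{t:main} to $[N]\in H_3(N;\Z)$.
\end{proof}

\begin{proof}[Proof of \cref{c:genus}]
Brock and Dunfield \cite{BD} construct closed hyperbolic $3$--manifolds $N_j$ with $b_1(N_j)=1$, with volumes $v_j\to\infty$ and with injectivity radii bounded away from zero, such that a generator of $H_2(N_j;\Z)$ has Thurston norm at least $e^{c_0v_j}$ for a fixed $c_0>0$.

Because of the bound on the injectivity radius, $N_j$ has a triangulation with $O(v_j)$ tetrahedra \cite[\S5.11]{Thurston}. So \cref{c:tetrahedra} gives covers $M_j\to M$ of degree $d_j=O(v_j)$ and degree one maps $M_j\to N_j$. Comparing simplicial volumes shows that $d_j\to\infty$.

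A degree one map is surjective on homology. Hence any family of surfaces which spans $H_2(M_j;\Q)$ contains a surface $\Sigma$ whose image in $H_2(N_j;\Z)$ is nonzero. By \cite[Corollary 6.18]{Gabai} the Thurston norm is unchanged if singular surfaces are allowed in its definition, so $-\chi(\Sigma)\ge e^{c_0v_j}$. The corollary follows after discarding finitely many $j$.
\end{proof}

\section{Torsion}\label{s:torsion}

It remains to prove \cref{t:torsion}. Let $S$ be a compact surface of positive genus with two boundary circles, oriented so that $\partial S=c_+-c_-$. Let $X$ be the $2$--complex obtained by attaching $c_+$ and $c_-$ to two disjoint circles $\gamma_+$ and $\gamma_-$, in each case by a $3$--fold covering map.

We need the following result, which is the case $n=3$ of the construction in \cite[Theorem 4.5, \S5 and Proposition 6.1]{CG}. For closed hyperbolic manifolds it is contained in \cite{Sun-VHT}.

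\begin{theorem}\label{t:CG}
Let $M$ be as in \cref{t:torsion}. For some choice of the genus of $S$, a finite-index subgroup of $\pi_1(M)$ retracts onto a subgroup isomorphic to $\pi_1(X)$.
\end{theorem}

Ascari and Fruchter \cite{AF} showed that arbitrary torsion occurs in the covers of complexes of this kind. We need such a statement with a bound on the degree.

A \emph{balanced system} consists of finitely many variables and finitely many relations of the form
\[
v_1+\dots+v_k=w_1+\dots+w_k,
\]
where $k\ge1$ may depend on the relation and the variables may repeat. We require every variable to occur, and we require the graph which joins each variable to the relations containing it to be connected. The \emph{length} of the system is the total number of terms in its relations. The \emph{group} of the system is the abelian group which it presents.

\begin{lemma}\label{l:system}
For every balanced system of length $\ell$ there is a connected cover $X'\to X$ of degree $3\ell$ such that the group of the system is a direct summand of $H_1(X';\Z)$.
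\end{lemma}

\begin{proof}
We first rewrite the system without changing its group. List each relation twice, the second time with its two sides exchanged. Every variable now occurs equally often on the left and on the right, and there are $\ell$ occurrences on each side in total. Replace every occurrence by a new variable, called positive if the occurrence is on the left and negative otherwise.

Suppose that an old variable has been replaced by $m$ positive and $m$ negative variables. Arrange these in a cycle of length $2m$ in which the signs alternate. For each of the $2m$ edges of the cycle, add the relation which equates its endpoints, with the positive one on the left. (If $m=1$, the same relation is added twice.) The new system is balanced and has the same group. It has $\ell$ positive and $\ell$ negative variables. Each positive variable occurs exactly three times, always on the left, and each negative variable occurs exactly three times, always on the right.

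Now take a connected $3$--fold cover of $\gamma_+$ for each positive variable, and one of $\gamma_-$ for each negative variable. The attaching map $c_\pm\to\gamma_\pm$ has three lifts to each such circle, and all of them are homeomorphisms. Assign these three lifts bijectively to the three occurrences of the variable.

For each relation with $k$ terms on each side, take a connected $k$--fold cover of $S$ which is trivial over $\partial S$. Such a cover exists because $S$ has positive genus. It has $k$ boundary circles over $c_+$, which we match with the terms on the left, and $k$ over $c_-$, which we match with the terms on the right. Attach each boundary circle to the circle of its variable by the assigned lift.

Every lift is used exactly once, so the resulting complex $X'$ covers $X$. The degree is $3\ell$, and $X'$ is connected because the graph of the system is. The group $H_1(X';\Z)$ is generated by the circles of the variables, the handles of the surfaces, and a basis for the cycles of that graph. Each surface imposes one relation, namely that its oriented boundary vanishes, and this is the corresponding relation of the system. Hence $H_1(X';\Z)$ is the direct sum of the group of the system and a free abelian group.
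\end{proof}

\begin{lemma}\label{l:binary}
For every nontrivial finite abelian group $A$ there is a balanced system of length at most $10\log_2|A|$ whose group is $\Z\oplus A$.
\end{lemma}

\begin{proof}
First let $A=\Z/n$ with $n\ge2$. The binary expansion of $n$ gives an increasing sequence from $1$ to $n$ with at most $2\log_2n$ steps, each of the form $k\mapsto2k$ or $k\mapsto k+1$. Take a variable $v_k$ for each term $k$ of the sequence, and one further variable $o$. For each step, impose the relation
\[
v_{2k}+o=v_k+v_k\qquad\text{or}\qquad v_{k+1}+o=v_k+v_1,
\]
according to its form. Together these say precisely that $v_k-o=k(v_1-o)$ for each $k$. Finally impose $v_n=o$. The group is then generated by $o$ and $v_1-o$, subject only to $n(v_1-o)=0$. The length is at most $8\log_2n+2\le10\log_2n$.

In general, write $A$ as a sum of nontrivial cyclic groups and take the union of their systems, using the same variable $o$ in all of them.
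\end{proof}

\begin{proof}[Proof of \cref{t:torsion}]
By \cref{t:CG} there are a subgroup $\Gamma\le\pi_1(M)$ of some finite index $k$ and a retraction $r\co\Gamma\to\pi_1(X)$. Given $A$, \cref{l:system,l:binary} provide a subgroup $H\le\pi_1(X)$ of index at most $30\log_2|A|$ such that $A$ is a summand of $H_1(H;\Z)$. The subgroup $r^{-1}(H)$ has the same index in $\Gamma$, and it retracts onto $H$. So $A$ is a summand of its abelianization, and
\[
d_M(A)\le30k\log_2|A| .
\]

The lower bound is a standard consequence of Hadamard's inequality. Fix a simplicial triangulation of $M$ with $t$ triangles, and lift it to a cover $M'$ of degree $d$. The torsion subgroup of $H_1(M';\Z)$ is the torsion subgroup of the cokernel of the boundary map $\partial_2$. Its order therefore divides every minor of $\partial_2$ whose size is the rank of $\partial_2$. The matrix of $\partial_2$ has $td$ columns, each of Euclidean length $\sqrt3$, so such a minor has absolute value at most $3^{td/2}$, and at least one is nonzero. Thus $|A|\le3^{t\,d_M(A)/2}$.
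\end{proof}

\end{document}
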